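\documentclass[reqno]{amsart}

\usepackage{hyperref}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\numberwithin{thm}{section}
\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ks}{ks}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\TOP}{\mathrm{TOP}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1.}}

\title[PL regularity of the extremal stratification]{PL regularity of the extremal stratification of Alexandrov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

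\begin{document}

\begin{abstract}
We prove Fujioka's conjecture that all iterated spaces of directions of an Alexandrov space without proper extremal subsets are homeomorphic to spheres.
We also show that such a space is a PL manifold if its dimension is not four.
Both results rest on a local normal form for regular maps along the extremal strata.
For an arbitrary Alexandrov topological manifold, we identify the Kirby--Siebenmann class with the dual of an extremal subset of codimension four.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}

This paper studies how regular an Alexandrov space is away from its extremal subsets.
Our main result is as follows.

\begin{thm}\label{thm:main}
Let $X$ be an $n$-dimensional Alexandrov space without proper extremal subsets.
\begin{enumerate}
\item Every iterated space of directions of $X$ is homeomorphic to a sphere.
\item The Kirby--Siebenmann class of $X$ vanishes.
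Hence, for $n\neq4$, the space $X$ is homeomorphic to a PL manifold, and to a smooth manifold if also $n\le7$.
\end{enumerate}
\end{thm}

By an \textit{Alexandrov space} we mean a finite-dimensional complete geodesic space with curvature bounded below \cite{BGP}.
Its \textit{extremal subsets}, defined by Perelman--Petrunin \cite{PP}, are closed singular sets modeled on the faces of a cube and on the strata of an orbit space.
The \textit{iterated spaces of directions} of $X$ are the spaces of directions of $X$, the spaces of directions of these, and so on.

We first describe what was known.
The Morse theory of \cite{Per:alex}, \cite{Per:mor}, \cite{PP} shows that the space in Theorem \ref{thm:main} is a topological manifold.
This alone does not make the spaces of directions spheres, as the double suspension of the Poincar\'e homology sphere shows (see Wu \cite{Wu} for what it does imply).
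Fujioka \cite[Theorem 1.2]{F} proved that, in the absence of proper extremal subsets, the first spaces of directions are spheres.
This led him to expect a PL structure, an expectation that he formulated as statement (1) above \cite[Conjecture 1.3]{F}.
He confirmed the conjecture for polyhedral spaces.
Its conclusion was also known for noncollapsed limits of Riemannian manifolds (Kapovitch \cite{K:reg}) and when all spaces of directions have radius greater than $\pi/2$ (Petrunin \cite{Pet}).

Statement (2) provides the PL structure itself.
Differentiable structures had been constructed on the almost regular part of an Alexandrov space \cite{OS}, \cite{KMS}, but the complement of that part can have codimension two.
Some hypothesis is necessary in (2), since there are Alexandrov topological manifolds with no PL structure; see Ge--Qian \cite{GQ} and Example \ref{ex:sharp}.

The obvious induction on dimension does not prove (1), because a space of directions of $X$ may well have proper extremal subsets \cite[\S5]{F}.
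We therefore replace iterated spaces of directions by fibers of Perelman's \textit{regular maps}, which lie in $X$ itself.
The difficulty is then to compare two different regular maps at one point.
We do this by deforming one into the other at points where the tangent cone splits off enough lines.

\subsection{Further results}

An Alexandrov space is the disjoint union of the main parts $\mathring E$ of its primitive extremal subsets $E$ (see Section \ref{sec:ext}).
These are the \textit{extremal strata}.
The following implicit function theorem holds along all of them.
Here $B^k$ is an open ball in $\R^k$ and $C(L)$ is the open cone over $L$.

\begin{thm}\label{thm:form}
Let $E$ be an $m$-dimensional primitive extremal subset of an Alexandrov space $X$.
There is a compact stratified set $L$, depending only on $E$, with the following property.
If a map $f$ to $\R^k$ is regular at $x\in\mathring E$, then a neighborhood of $x$ in $X$ admits a stratum-preserving homeomorphism onto
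\[B^k\times B^{m-k}\times C(L)\]
under which $f$ becomes the projection to $B^k$.
\end{thm}

The case $k=0$ is the main theorem of \cite{F}, which says that the extremal stratification is CS in the sense of Siebenmann \cite{Si}.
The case $k>0$ does not follow from it, because Euclidean factors cannot be cancelled topologically.
The link $L$ is itself a fiber of a regular map, so we obtain an affirmative answer to \cite[Question 3.4]{F}.

\begin{cor}\label{cor:cs}
Every fiber of a regular map, stratified by its intersections with the extremal strata, is a CS set.
So are the links $L$ and all their iterated links.
\end{cor}

The PL statement also extends to every stratum.

\begin{thm}\label{thm:pl}
Every extremal stratum of an Alexandrov space has vanishing Kirby--Siebenmann class.
In particular, every extremal stratum of dimension different from $4$ admits a PL structure.
\end{thm}

If the whole space is a topological manifold, we can locate the obstruction to a global PL structure exactly.

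\begin{thm}\label{thm:ks}
Let $X$ be an Alexandrov space that is a topological manifold of dimension $n\ge5$.
Let $P$ be the closure of the set of points whose tangent cone is isometric to $\R^{n-4}\times C(\Sigma)$ with $\Sigma$ homeomorphic to the Poincar\'e homology sphere.
Then $P$ is either empty or an extremal subset of dimension $n-4$.
It has a fundamental class modulo $2$, and this class is Poincar\'e dual to $\ks(X)$.
Thus $X$ admits a PL structure if and only if $P$ is null-homologous modulo $2$.
\end{thm}

Homology is understood in the Borel--Moore sense when $X$ is noncompact.
Theorem \ref{thm:ks} is the counterpart of the formula that computes the Kirby--Siebenmann class of a triangulated manifold from the Rokhlin invariants of its three-dimensional links \cite{GS}, \cite{Mat}.
No triangulation is used in our proof.
One consequence is a volume criterion with a sharp constant.

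\begin{cor}\label{cor:vol}
An Alexandrov topological manifold $X$ of dimension $n\ge5$ admits a PL structure if $\vol\Sigma_x>\frac1{120}\vol S^{n-1}$ for all $x\in X$.
The inequality cannot be replaced by a weak one.
\end{cor}

\begin{rem}
For a closed four-dimensional stratum, the vanishing of the Kirby--Siebenmann class does not imply the existence of a PL structure.
Our argument gives only the vanishing in that case.
\end{rem}

Two of the ideas used below come from earlier work.
The reverse induction on the rank of a regular map is Perelman's, and it is the basis of the constancy arguments along extremal strata in \cite{PP} and \cite{F}.
The smoothability of families of low-dimensional fibers was exploited for convergent sequences of Riemannian manifolds by Grove--Wilhelm \cite{GW} and Pro--Wilhelm \cite{PW}.

\step{Organization}
Section \ref{sec:pre} states the known results that we use.
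Section \ref{sec:def} is about deformations of regular maps.
In Section \ref{sec:form} we prove Theorem \ref{thm:form}, Corollary \ref{cor:cs}, and Theorem \ref{thm:main}(1).
Section \ref{sec:lin} constructs a vector bundle structure on the tangent microbundle outside a set of codimension four.
In Section \ref{sec:pl} we compute the remaining obstruction and prove Theorems \ref{thm:pl}, \ref{thm:main}(2), and \ref{thm:ks}.

\section{Preliminaries}\label{sec:pre}

Throughout, $X$ is an $n$-dimensional Alexandrov space.

\subsection{Tangent cones and strainers}

We write $\Sigma_x$ and $T_x=C(\Sigma_x)$ for the space of directions and the tangent cone at $x$.
For a closed set $A\not\ni x$, we denote by $A'_x\subset\Sigma_x$ the set of directions of shortest paths from $x$ to $A$.
The differential of a function $u$ is denoted by $D_xu$, and comparison angles by $\tilde\angle$.

A \textit{$(k,\delta)$-strainer} at $x$ consists of pairs $(a_i,b_i)$, $1\le i\le k$, such that $\tilde\angle a_ixb_i>\pi-\delta$ and the comparison angles at $x$ between members of different pairs exceed $\pi/2-\delta$.
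We call $x$ \textit{$k$-split} if $T_x$ splits off $\R^k$ isometrically.
This holds if $x$ is $(k,\delta)$-strained for every $\delta>0$.

\begin{thm}[{\cite[10.6]{BGP}}]\label{thm:dim}
The set of points that are not $(k,\delta)$-strained has Hausdorff dimension at most $k-1$.
Hence so does the set of points that are not $k$-split.
\end{thm}

Fix $x$ and finitely many functions $u=d(A,\cdot)$ with $x\notin A$.
Under rescaling at $x$, the space converges to the cone $T_x$ and $u-u(x)$ converges to the homogeneous function $D_xu$.
Therefore each $y$ close to $x$ has an \textit{outward point} $y^*$, corresponding to twice the position of $y$ in $T_x$, such that
\begin{equation}\label{eq:out}
\begin{gathered}
d(y,y^*)=(1+o(1))\,d(x,y),\qquad\tilde\angle xyy^*=\pi-o(1),\\
u(y^*)-u(x)=2(u(y)-u(x))+o(d(x,y))
\end{gathered}
\end{equation}
as $y\to x$.

\subsection{Regular maps}

We follow \cite{Per:mor} and \cite[\S6]{K:stab}.
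An \textit{admissible function} is a finite sum
\[u=\sum_\alpha\varphi_\alpha(d(A_\alpha,\cdot)),\]
where the $A_\alpha$ are closed and the $\varphi_\alpha$ are twice differentiable, nondecreasing, and concave.
It is considered on the complement of the $A_\alpha$, where it is semiconcave, and its representation is part of the data.
With the \textit{coefficients} $c_\alpha=\varphi_\alpha'(d(A_\alpha,x))\ge0$, we have
\[D_xu(\xi)=-\sum_\alpha c_\alpha\cos d((A_\alpha)'_x,\xi),\qquad\xi\in\Sigma_x.\]
The homogeneous extension of $D_xu$ to $T_x$ is concave.
If $v$ is another admissible function, with sets $B_\beta$ and coefficients $e_\beta$, we put
\[\langle D_xu,D_xv\rangle=\sum_{\alpha,\beta}c_\alpha e_\beta\cos d((A_\alpha)'_x,(B_\beta)'_x).\]
Here the distance between two sets is the minimum distance.
This product is upper semicontinuous in $x$.

\begin{dfn}\label{dfn:reg}
A map $f=(f_1,\dots,f_k)$ with admissible coordinates is \textit{regular} at $x$ if
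\begin{enumerate}
\item $\langle D_xf_i,D_xf_j\rangle<0$ for $i\ne j$;
\item there is an \textit{ascending direction} $\xi\in\Sigma_x$, that is, $D_xf_i(\xi)>0$ for all $i$.
\end{enumerate}
The composition of such a map with a bi-Lipschitz homeomorphism between open subsets of $\R^k$ is also called regular.
We call $k$ the \textit{rank}, and we allow $k=0$.
We say that $f$ is \textit{complementable} at $x$ if $(f,u)$ is regular at $x$ for some function $u$.
\end{dfn}

Regularity and complementability are open conditions.
If $\Sigma_x$ contains $k+1$ directions with pairwise distance greater than $\pi/2$, then there is a regular distance map $(d(a_1,\cdot),\dots,d(a_k,\cdot))$ at $x$.

\subsection{Extremal subsets}\label{sec:ext}

A closed set $E\subset X$ is \textit{extremal} if, for each $q\notin E$, the function $d(q,\cdot)$ is not regular at any local minimum point of its restriction to $E$.
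It follows from the definition that $E\times\R^N$ is then extremal in $X\times\R^N$.

We use the following facts from \cite{PP}; see also \cite[\S2.5, \S3]{F}.
The extremal subsets form a locally finite family, and each point lies in a smallest one.
An extremal subset $E$ arising in this way is \textit{primitive}, and its \textit{main part} $\mathring E$ is the set of points for which $E$ is the smallest extremal subset.
The main part is open in $E$ and is a topological manifold of dimension $m=\dim E$.
No regular map at a point of $E$ has rank greater than $m$, and rank $m$ occurs at some point of $\mathring E$.
The space $X$ itself is primitive.

\subsection{The fibration and stability theorems}

The next theorem is due to Perelman \cite{Per:mor}.
Its compatibility with extremal subsets is due to Kapovitch \cite[\S9]{K:stab}.
We use it in the form recorded in \cite[\S\S2.4--2.5]{F}.
A product decomposition \textit{respects extremal subsets} if each of them is a product with the Euclidean factor.

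\begin{thm}\label{thm:fib}
Let $f$ be a regular map of rank $k$ on an open set $U\subset X$, and let $x\in U$.
\begin{enumerate}
\item Near $x$, the map $f$ is the projection of a product $B^k\times Z$, where $Z$ is a neighborhood of $x$ in its fiber.
If the fiber through $x$ is compact, the same holds near the whole fiber.
These products respect extremal subsets.
\item If $f$ is not complementable at $x$, then $x$ has arbitrarily small neighborhoods $K\cong B^k\times C(L)$, with $L$ compact and possibly empty, such that the following hold.
The map $f$ is the first projection, and $x$ lies in the \textit{core} $B^k\times\{o\}$.
If $g:K\to[0,1)$ is the radial coordinate of the cone, then $(f,g)$ is regular outside the core.
Each extremal subset meeting $K$ corresponds to the product of $B^k$ with a subcone.
\end{enumerate}
\end{thm}

We call $K$ in (2) a \textit{canonical neighborhood}.
We also need the local form of the parametrized stability theorem.

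\begin{thm}[{\cite[4.3]{Per:alex}, \cite[\S7]{K:stab}}]\label{thm:stab}
Let $(X_i,x_i)\to(Y,y)$ be a convergent sequence of pointed $n$-dimensional Alexandrov spaces with a uniform lower curvature bound, where $\dim Y=n$.
Let $f=(d(a_1,\cdot),\dots,d(a_k,\cdot))$ be regular at $y$, and define $f_i$ on $X_i$ using points that converge to the $a_j$.
Then there are a neighborhood $U$ of $y$ and, for large $i$, open embeddings $\theta_i:U\to X_i$ such that $f_i\circ\theta_i=f$.
The $\theta_i$ approximate the convergence, their images contain $x_i$, and $f_i$ is regular on these images.
\end{thm}

In particular, each point $x\in X$ has a neighborhood homeomorphic to $T_x$.

\subsection{The Kirby--Siebenmann class}

Our reference is \cite[Essays IV and V]{KS}.
Let $M$ be a topological manifold without boundary and $\tau M$ its tangent microbundle.
The class $\ks(M)\in H^4(M;\Z_2)$ is the only obstruction to lifting the stable classifying map $M\to B\TOP$ to $B\mathrm{PL}$.
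For $\dim M\ge5$, it vanishes if and only if $M$ has a PL structure.
Manifolds of dimension at most $3$ have PL structures, and PL manifolds of dimension at most $7$ are smoothable.

A \textit{linearization} of a microbundle is an isomorphism from a vector bundle to it.
A homotopy class of linearizations of $\tau M$ over an open set $U$ determines a relative obstruction in $H^4(M,U;\Z_2)$, whose image in $H^4(M;\Z_2)$ is $\ks(M)$.

Let $\TOP(j)$ be the simplicial group of germs of homeomorphisms of $(\R^j,0)$.
The inclusion
\begin{equation}\label{eq:low}
\GL(j)\to\TOP(j)\quad\text{is a weak homotopy equivalence for }j\le3.
\end{equation}
For $j=3$ this is a form of Hatcher's theorem \cite{Hat}.
We also use the topological Poincar\'e conjecture in all dimensions, and the fact that the only homology $3$-spheres with finite fundamental group are $S^3$ and the Poincar\'e sphere (see \cite{MT} for dimension three).

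\section{Deformations of regular maps}\label{sec:def}

\begin{dfn}
Let $f$ be regular at $x$.
The \textit{fiber germ} $Z(f,x)$ is the germ at $x$ of $f^{-1}(f(x))$, together with its intersections with all extremal subsets of $X$.
An \textit{isomorphism} of fiber germs is a germ of a pointed homeomorphism that preserves each of these intersections.
\end{dfn}

Fiber germs are unaffected by a change of coordinates in the target, so in this section we may assume that all regular maps have admissible coordinates.
Our goal is the following.

\begin{prop}\label{prop:split}
If $x$ is $k$-split, then any two regular maps of rank $k$ at $x$ have isomorphic fiber germs at $x$.
\end{prop}

We deform regular maps by translating the arguments of the functions $\varphi_\alpha$.
For $t\in\R^N$ and fixed vectors $v_\alpha\in\R^N$, consider the map $f_t$ with coordinates
\begin{equation}\label{eq:fam}
f_{t,i}=\sum_{\alpha\in I_i}\varphi_\alpha(d(A_\alpha,\cdot)+v_\alpha\cdot t),\qquad1\le i\le k.
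\end{equation}

\begin{lem}\label{lem:fam}
If $f_{t_0}$ is regular at $x$, then $(y,t)\mapsto(f_t(y),t)$ is regular at $(x,t_0)$ as a map on $X\times\R^N$.
\end{lem}

\begin{proof}
The function $d(A,y)+v\cdot t$ on $X\times\R^N$ has Lipschitz constant $\sqrt{1+|v|^2}$.
It decreases at exactly this rate when $y$ moves toward $A$ and $t$ moves in the direction $-v$, with speeds in the ratio $1:|v|$.
Near $(x,t_0)$ it is therefore an increasing affine function of the distance from a nearby sublevel set.
The directions to that set are the normalizations of $(\xi,-v)$ with $\xi\in A'_x$.
Linear functions of $t$ are treated in the same way, using half-spaces.

Thus each $f_{t,i}$ is admissible on $X\times\R^N$, and remains so after adding a linear function of $t$.
The product of the differentials of two such functions is their product on $X$ plus the Euclidean product of their gradients in $t$.

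Choose unit vectors $\mu_0,\dots,\mu_N\in\R^N$ with pairwise negative products, and let $\eta>0$ be small.
Add to $f_{t,i}$ the linear function of $t$ that makes its $t$-gradient at $(x,t_0)$ equal to $\eta\mu_0$.
Replace the coordinates of $t$ by $\mu_j\cdot t$, $1\le j\le N$.
This is a linear change of the target.
The pairwise products are now
\[\langle D_xf_{t_0,i},D_xf_{t_0,j}\rangle+\eta^2,\qquad\eta\,\mu_0\cdot\mu_j,\qquad\mu_i\cdot\mu_j,\]
and all are negative.
If $\xi$ is ascending for $f_{t_0}$, then $(\xi,-\eta\mu_0)$ is ascending for the new map.
\end{proof}

The trivialization given by Theorem \ref{thm:fib} need not fix $x$, so the next lemma requires an additional argument.

\begin{lem}\label{lem:const}
If $f_{t_0}$ is regular at $x$, then $Z(f_t,x)\cong Z(f_{t_0},x)$ for all $t$ near $t_0$.
\end{lem}

\begin{proof}
\step{Step 1}
We construct a radial function on the fibers through $x$.
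Choose a point $a$ joined to $x$ by a unique shortest path whose direction is ascending for $f_{t_0}$.
By semicontinuity, there is $\varepsilon>0$ such that
\[\langle D_yf_{t,i},D_yd(a,\cdot)\rangle<-\varepsilon\]
for all $(y,t)$ near $(x,t_0)$.
In particular, $D_yf_{t,i}(\xi)>\varepsilon$ for $\xi\in a'_y$.
Put
\[\rho=d(x,\cdot)+\tfrac14\bigl(d(a,\cdot)-d(a,x)\bigr).\]
We claim that $(f_t,\rho)$ is regular at every $y\ne x$ that is close to $x$ and satisfies $f_t(y)=f_t(x)$.

The following estimates hold as $y\to x$, uniformly in $t$ near $t_0$.
Let $y^*$ be an outward point, and let $\zeta\in x'_y$ and $\zeta^*\in(y^*)'_y$.
By \eqref{eq:out}, we have $f_t(y^*)=f_t(y)+o(d(x,y))$.
Semiconcavity along the shortest paths from $y$ to $x$ and to $y^*$ gives
\[D_yf_{t,i}(\zeta)\ge-o(1),\qquad D_yf_{t,i}(\zeta^*)\ge-o(1).\]
Every direction in $x'_y$ is at distance $\pi-o(1)$ from $\zeta^*$, so $\diam x'_y=o(1)$.
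Hence
\[\langle D_yf_{t,i},D_y\rho\rangle\le-D_yf_{t,i}(\zeta)+o(1)-\varepsilon/4<0.\]
Let $w\in T_y$ be a midpoint of $\zeta^*$ and $\xi/4$.
By concavity of the differentials,
\[2D_yf_{t,i}(w)\ge\varepsilon/4-o(1)>0,\qquad2D_y\rho(w)\ge\tfrac34-\tfrac5{16}-o(1)>0.\]
This proves the claim.

\step{Step 2}
Fix a small $r>0$ and let $L_t=\{y\mid f_t(y)=f_t(x),\ \rho(y)=r\}$.
This set is compact, since $\rho$ is comparable to $d(x,\cdot)$.
By Step 1 and Theorem \ref{thm:fib}(1), the function $\rho$ makes $\{f_t=f_t(x),\ 0<\rho\le r\}$ a trivial bundle over $(0,r]$, respecting extremal subsets.
Thus $Z(f_t,x)$ is the germ of the cone over $L_t$.

By Lemma \ref{lem:fam}, the map
\[(y,t)\mapsto(f_t(y)-f_t(x),\rho(y),t)\]
is regular along $L_{t_0}\times\{t_0\}$.
Theorem \ref{thm:fib}(1) on $X\times\R^N$ now gives homeomorphisms $L_t\to L_{t_0}$ that preserve the extremal subsets of $X$.
Their cones are the required isomorphisms.
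\end{proof}

By a \textit{formal differential} at $x$ we mean a $k$-tuple of finite formal sums $\sum c_A[A]$ of closed sets $A\not\ni x$, with $c_A\ge0$.
Conditions (1) and (2) of Definition \ref{dfn:reg} make sense for formal differentials.
A \textit{path} of formal differentials is one in which the coefficients vary continuously and only finitely many sets occur.

\begin{lem}\label{lem:path}
If the formal differentials of $f$ and $f'$ at $x$ are joined by a path of regular formal differentials, then $Z(f,x)\cong Z(f',x)$.
\end{lem}

\begin{proof}
We form a family \eqref{eq:fam} with an independent parameter $t_\alpha\in[0,1]$ for each term.
Its terms are those of $f$, those of $f'$, and, in each coordinate, one auxiliary term for each set occurring in the path.
For the auxiliary terms we take $\varphi_\alpha$ linear with large slope.
Put $r_\alpha=d(A_\alpha,x)$.
Multiply each $\varphi_\alpha'$ by a smooth nonincreasing cutoff function that equals $1$ near $r_\alpha$ and vanishes beyond $r_\alpha+1/2$.
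The terms remain admissible.
Near $x$, a term is unchanged for $t_\alpha=0$ and is constant for $t_\alpha=1$.
So, up to constants, the germs of $f$ and $f'$ belong to the family.

The coefficient of a term is a continuous monotone function of its parameter.
Hence the map from the cube of parameters onto the box of coefficients is a closed map with connected fibers.
In particular, preimages of connected sets are connected.

In this box, the coefficients of $f$ and $f'$ are joined by a regular path.
Indeed, we first transfer the coefficients of $f$ to the auxiliary terms with the same sets, then follow the given path, and finally transfer the coefficients to the terms of $f'$.
By Lemma \ref{lem:const}, the isomorphism class of $Z(f_t,x)$ is constant on the preimage of this path.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:split}]
The case $k=0$ is trivial.
If $k=1$, we replace $X$ by $X\times\R$ and $f$ by $(f,t)$, which is regular by Lemma \ref{lem:fam} and has the same fiber.
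So we assume $k\ge2$ and write $T_x=\R^k\times K$.

We will construct paths of regular formal differentials that also use the directions $\pm e_j\in\R^k$ of the coordinate axes.
With these directions we can add arbitrary linear functions on $\R^k$.
They need not be directions of shortest paths.
However, they can be approximated by directions of unique shortest paths, and a compact regular path stays regular under such an approximation.

\step{Step 1}
Replace each set $A_\alpha$ occurring in $f$ by an interior point of a shortest path from $x$ to $A_\alpha$.
This replaces $(A_\alpha)'_x$ by one of its elements $\xi_\alpha$.
The products do not increase and the directional derivatives do not decrease, so the straight path to the new formal differential is regular.

Write $\xi_\alpha=(p_\alpha,w_\alpha)\in\R^k\times K$.
The restriction of the differential to $\R^k$ is now linear, with a matrix $V$.
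For $i\ne j$, the product of the $i$-th and $j$-th coordinates is
\[(VV^T)_{ij}+\Phi_{ij},\qquad\Phi_{ij}=\sum_{\alpha\in I_i,\ \beta\in I_j}c_\alpha c_\beta\langle w_\alpha,w_\beta\rangle.\]
After adding a small linear map, we may assume that $V$ is invertible.

\step{Step 2}
We remove the part coming from $K$.
Put $\Phi_{ii}=\lambda$, with $\lambda$ so large that $\Phi$ is positive definite.
For $0\le s\le1$, set
\[\Gamma_s=VV^T+(1-s^2)\Phi,\qquad V_s=\Gamma_s^{1/2}\Gamma_1^{-1/2}V.\]
Then $V_s$ is invertible, $V_1=V$, and $V_sV_s^T=\Gamma_s$.
Multiply the formal differential by $s$ and add the linear map $V_s-sV$.
The product of the $i$-th and $j$-th coordinates becomes
\[(\Gamma_s)_{ij}+s^2\Phi_{ij}=(VV^T)_{ij}+\Phi_{ij}<0.\]
There is an ascending direction in $\R^k$, because $V_s$ is invertible.
At $s=0$ we arrive at an invertible linear map whose rows have pairwise negative products.

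\step{Step 3}
The Gram matrices of such linear maps form a convex set.
By polar decomposition, the maps themselves form two path components, distinguished by the sign of the determinant.
Exchanging two coordinates changes this sign and does not change the fiber.
Thus, after such an exchange if necessary, any two regular maps are joined by a regular path.
Lemma \ref{lem:path} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:form}}\label{sec:form}

We first show that any type of isolated singularity of regular fibers propagates along an extremal subset.

Let $\mathcal P$ be a class of fiber germs that is closed under isomorphism.
We say that $\mathcal P$ is \textit{$k$-isolated} if $Z(f,y)\notin\mathcal P$ whenever $f$ has rank $k$ and is complementable at $y$.

\begin{prop}\label{prop:ext}
Let $\mathcal P$ be $k$-isolated.
Let $N$ be the set of points $x$ such that $Z(f,x)\in\mathcal P$ for some regular map $f$ of rank $k$ at $x$.
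\begin{enumerate}
\item If $f$ is any regular map of rank $k$ on an open set $U$, then
\[\bar N\cap U=N\cap U=\{y\in U\mid Z(f,y)\in\mathcal P\},\]
and $f$ is a local homeomorphism from this set to $\R^k$.
\item There is no regular map of rank greater than $k$ at any point of $\bar N$.
\item The set $\bar N$ is extremal.
\end{enumerate}
\end{prop}

\begin{proof}
\step{Step 1}
For $f$ regular of rank $k$ on $U$, put $N(f)=\{y\in U\mid Z(f,y)\in\mathcal P\}$.
If $f$ is complementable at $x\in U$, then $N(f)$ misses a neighborhood of $x$.
Otherwise, let $K$ be a canonical neighborhood of $x$.
The map $f$ is complementable outside the core, and its fiber germs at all points of the core are isomorphic.
Hence $N(f)\cap K$ is either empty or equal to the core.
It follows that $N(f)$ is closed in $U$ and that $f|_{N(f)}$ is a local homeomorphism to $\R^k$.

\step{Step 2}
We prove (1) and (2).
Let $x\in N\cap U$, say $x\in N(f')$.
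The Lipschitz map $f'$ sends every neighborhood of $x$ in $N(f')$ onto a neighborhood in $\R^k$.
By Theorem \ref{thm:dim}, there are $k$-split points of $N(f')$ arbitrarily close to $x$.
They belong to $N(f)$ by Proposition \ref{prop:split}.
Since $N(f)$ is closed in $U$, we get $x\in N(f)$.
This proves (1).

Suppose that there is a regular map of larger rank at $x$, which we may take to have admissible coordinates.
Its first $k$ coordinates form a map that is complementable near $x$.
By (1), we have $x\notin\bar N$.
This proves (2).

\step{Step 3}
We show by reverse induction on $j$ that every regular map $f$ of rank $j$ restricts to an open map on $\bar N$.
For $j\ge k$ this follows from (1) and (2).

Let $j<k$, and let $f$ be regular at $x\in\bar N$.
If $f$ is complementable at $x$, we apply the induction hypothesis to a complemented map.
Otherwise, let $K\cong B^j\times C(L)$ be a canonical neighborhood of $x$.
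By (1), the set $N\cap K$ contains a topological $k$-ball, which cannot lie in the $j$-dimensional core.
So the domain of the map
\[(f,g):\bar N\cap(K\setminus g^{-1}(0))\to B^j\times(0,1)\]
is nonempty.
This map is proper, and it is open by the induction hypothesis.
Hence it is surjective.
Letting $g\to0$, we see that $\bar N$ contains the core.
Therefore $f|_{\bar N}$ is open at $x$.

In particular, a distance function cannot be regular at a local minimum point of its restriction to $\bar N$.
This is (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:form}]
Choose $p\in\mathring E$ and a regular map $f_0$ of rank $m$ at $p$.
It is not complementable, so it has a canonical neighborhood $B^m\times C(L)$.
In this neighborhood $E$ is the core, because $E$ contains no point at which $(f_0,g)$ is regular.
We give $L$ its intersections with the extremal subsets, and regard $C(L)$ as the germ $Z(f_0,p)$.
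By Theorem \ref{thm:fib}(1), it is enough to prove that
\begin{equation}\label{eq:form}
Z(f,x)\cong\R^{m-k}\times C(L)
\end{equation}
for every $x\in\mathring E$ and every regular map $f$ of rank $k$ at $x$.
We use reverse induction on $k\le m$.

\step{Step 1}
Let $k=m$, and let $\mathcal P$ be the isomorphism class of $Z(f_0,p)$.
Every germ in $\mathcal P$ is based at a point of $E$, where no regular map has rank $m+1$.
So $\mathcal P$ is $m$-isolated.
The extremal subset $\bar N$ of Proposition \ref{prop:ext} contains $p\in\mathring E$, and therefore contains $E$.
Now \eqref{eq:form} follows from Proposition \ref{prop:ext}(1).

\step{Step 2}
Let $k<m$.
Let $\mathcal P$ consist of the germs that are based at a point of $\mathring E$ and are not isomorphic to $\R^{m-k}\times C(L)$.
If $f$ has rank $k$ and $(f,u)$ is regular at $y\in\mathring E$, then Theorem \ref{thm:fib}(1) and the induction hypothesis give
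\[Z(f,y)\cong\R\times Z((f,u),y)\cong\R^{m-k}\times C(L).\]
So $\mathcal P$ is $k$-isolated.

If the corresponding set $N$ were nonempty, then the extremal subset $\bar N$ would meet $\mathring E$, and hence would contain $p$.
But there is a regular map of rank $m>k$ at $p$, contrary to Proposition \ref{prop:ext}(2).
Thus $N$ is empty, which proves \eqref{eq:form}.

Finally, $L$ is a fiber of the regular map $(f_0,g)$.
Applying \eqref{eq:form} to all primitive extremal subsets, we see that the extremal strata meet $L$ in manifolds.
So $L$ is a stratified set.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cs}]
Formula \eqref{eq:form} is the local condition that defines a CS set.
The links appearing in it are again compact fibers of regular maps, so the same formula applies to them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
We prove more generally that, in any Alexandrov space $X$, all iterated spaces of directions at a point $x\in\mathring X$ are spheres.
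Theorem \ref{thm:form} for $E=X$, where $L$ is empty, says that all regular fibers in $\mathring X$ are topological manifolds.

Let $\Sigma$ be obtained by taking a space of directions $k+1$ times, starting at $x$.
Then $Y=\R^k\times C(\Sigma)$ is an iterated tangent cone.
By a diagonal argument, it is a pointed limit of rescalings $(\lambda_iX,x_i)$ with $\lambda_i\to\infty$ and $x_i\to x$.

Let $a_0,\dots,a_k$ be the vertices of a regular simplex centered at the origin of $\R^k\times\{o\}$.
The map $f=(d(a_1,\cdot),\dots,d(a_k,\cdot))$ is regular at the vertex of $Y$.
Its fibers are given by equations
\begin{equation}\label{eq:graph}
|v-a_j|^2+|w|^2=\text{const}_j,\qquad(v,w)\in\R^k\times C(\Sigma).
\end{equation}
By the implicit function theorem, near the vertex they are graphs over open subsets of $C(\Sigma)$.
Theorem \ref{thm:stab} embeds the fiber through the vertex, locally, as an open subset of a regular fiber in $\mathring X$.
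Hence $C(\Sigma)$ is a topological manifold.

The same argument applies to the spaces of directions of $\Sigma$, so $\Sigma$ is a closed topological manifold.
Since its cone is a manifold, $\Sigma$ is a homotopy sphere, and therefore a topological sphere.
\end{proof}

\section{Linearization of the tangent microbundle}\label{sec:lin}

In this section and the next, $E\subset X$ is a primitive extremal subset of dimension $m\ge4$, and $M$ is an open subset of $E$ that is a topological $m$-manifold.
The cases of interest are $M=\mathring E$ and $M=X$.

We fix $\delta>0$ sufficiently small in terms of $n$.
The symbol $\varkappa(\delta)$ denotes quantities that depend only on $n$ and $\delta$ and tend to $0$ with $\delta$.
Let $M^\delta\subset M$ be the open set of points that are $(m-3,\delta)$-strained in $X$.

Our aim is to linearize $\tau M$ over $M^\delta$.
Locally, a strainer gives a submersion with three-dimensional fibers, and \eqref{eq:low} applies.
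Different strainers at the same point may span different subspaces, so we cannot simply average them.
We will instead average the corresponding projections and use the gaps in the spectrum.

\subsection{Three lemmas}

\begin{lem}\label{lem:hom}
The fibers in $M\times\R^N$ of a regular map of rank $k$ on $X\times\R^N$ are homology manifolds of dimension $m+N-k$.
If this dimension is at most $3$, they are topological manifolds.
\end{lem}

\begin{proof}
By Theorem \ref{thm:fib}(1), the product of a fiber with $\R^k$ is locally a manifold, which proves the first statement.
For the second, use induction on the dimension of the fiber.
At a complementable point, the fiber is the product of $\R$ with a fiber of smaller dimension.
At any other point, it is the cone over a compact fiber of smaller dimension.
The latter is a closed manifold of dimension at most $2$ with the homology of a sphere, so it is a sphere.
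\end{proof}

\begin{lem}\label{lem:euc}
Let $x\in E$, and let $\Lambda\subset\Sigma_x$ be the set of directions at distance greater than $\pi-\delta$ from some other direction.
There is a map $\Lambda\to S^{m-1}$ that changes distances by at most $\varkappa(\delta)$.
\end{lem}

\begin{proof}
Take a sequence of counterexamples with $\delta\to0$, and pass to a Gromov--Hausdorff limit $\Sigma$ of the spaces of directions.
By the splitting theorem for $C(\Sigma)$, the points of $\Sigma$ having an antipode form a round sphere $S^{l-1}$.
All limit points of the sets $\Lambda$ lie in this sphere.
If $l>m$, then $S^{l-1}$ contains $m+2$ points with pairwise distance greater than $\pi/2$, and so do the approximating spaces.
This gives a regular map of rank $m+1$ at a point of an $m$-dimensional extremal subset, which is impossible.
Hence $l\le m$, and the required maps exist for all late terms of the sequence, a contradiction.
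\end{proof}

We call a map a \textit{submersion} if it is locally the projection of a product.
We need linear combinations of distance functions with variable coefficients of either sign.
These are not admissible, but an extra Euclidean factor removes the difficulty.

\begin{lem}\label{lem:sub}
Let $x\in M$, and suppose that $\tilde\angle a_\alpha xb_\alpha>\pi-\delta$ for $1\le\alpha\le N$.
Let $\theta_{\alpha\beta}$ be the angle between chosen shortest paths from $x$ to $a_\alpha$ and $a_\beta$, and put
\[u_\alpha=-\exp\bigl(d(a_\alpha,x)-d(a_\alpha,\cdot)\bigr).\]
Let $c$ be a real $k\times N$ matrix, $k\le m$, such that for all $i,j$,
\[\sum_\alpha|c_{i\alpha}|\le5n,\qquad\Bigl|\sum_{\alpha,\beta}c_{i\alpha}c_{j\beta}\cos\theta_{\alpha\beta}-I_{ij}\Bigr|\le\frac1{100n},\]
where $I$ is the identity matrix.
Then the map
\[(C,y)\mapsto(C,Cu(y))\]
on $\R^{k\times N}\times M$ is a submersion near $(c,x)$.
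Its fibers are topological manifolds if $m-k\le3$.
\end{lem}

\begin{proof}
Write $c=c^+-c^-$, where $c^\pm$ have positive entries and $\sum_\alpha(c^+_{i\alpha}+c^-_{i\alpha})\le6n$.
Define admissible functions
\[W_i=\sum_\alpha\frac{c^+_{i\alpha}+c^-_{i\alpha}}2\,d(b_\alpha,\cdot),\qquad U_i^\pm=\sum_\alpha c^\pm_{i\alpha}u_\alpha+W_i.\]
The directions to $b_\alpha$ are almost opposite to those to $a_\alpha$.
Hence $\langle D_xU_i^+,D_xU_j^+\rangle$ and $\langle D_xU_i^-,D_xU_j^-\rangle$ are within $\varkappa(\delta)$ of $\frac14\sum c_{i\alpha}c_{j\beta}\cos\theta_{\alpha\beta}$, and $\langle D_xU_i^+,D_xU_j^-\rangle$ is within $\varkappa(\delta)$ of its negative.

Choose a basis $\mu_1,\dots,\mu_k$ of $\R^k$ with $|\mu_i|^2=1/8$ and $\mu_i\cdot\mu_j=-1/(16n)$ for $i\neq j$.
On $X\times\R^k$, consider the $2k$ functions
\[U_i^+(y)+\mu_i\cdot s,\qquad U_i^-(y)+\mu_i\cdot s.\]
The product of the two functions with the same index is at most $-\frac14+\frac1{400n}+\frac18+\varkappa(\delta)$.
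Every other product is at most $\frac1{400n}-\frac1{16n}+\varkappa(\delta)$.
All of these are negative, and there is an ascending direction in the factor $\R^k$.
So these functions form a regular map at $(x,0)$.

Now replace $c^+_{i\alpha}u_\alpha$ by $e^{-t_{i\alpha}}c^+_{i\alpha}u_\alpha$, leaving $W_i$ unchanged.
This is a family of the form \eqref{eq:fam}.
By Lemma \ref{lem:fam} and Theorem \ref{thm:fib}(1), the $2k$ functions together with $t$ define a submersion on $M\times\R^k\times\R^{k\times N}$ near $(x,0,0)$.

Use $s_i'=U_i^-(y)+\mu_i\cdot s$ as new coordinates on $\R^k$, and subtract the second group of functions from the first.
The submersion becomes
\[(y,s',t)\mapsto(C(t)u(y),s',t),\qquad C(t)_{i\alpha}=e^{-t_{i\alpha}}c^+_{i\alpha}-c^-_{i\alpha}.\]
The map $t\mapsto C(t)$ is a local homeomorphism.
Fixing $s'$ proves the first assertion, and Lemma \ref{lem:hom} gives the second.
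\end{proof}

\subsection{Weighted strainers}

Let $Q$ be a locally finite polyhedron and $x:Q\to M^\delta$ a continuous map.

\begin{dfn}
A \textit{system} over $Q$ consists of the following data.
\begin{enumerate}
\item A locally finite partition of unity $\{w_j\}$ on $Q$.
\item For each $j$, points $a_{j1},\dots,a_{j,m-3}$ that, for every $z\in\supp w_j$, are the first members of the pairs of an $(m-3,\delta)$-strainer at $x(z)$.
We write $\alpha=(j,i)$ and $w_\alpha=w_j$.
\item Continuous functions $B_{\alpha\beta}=B_{\beta\alpha}$ on $\supp w_\alpha\cap\supp w_\beta$ such that
\[|B_{\alpha\beta}(z)-\cos\angle a_\alpha x(z)a_\beta|\le10\delta\]
for all choices of shortest paths.
\end{enumerate}
\end{dfn}

Systems exist.
Items (1) and (2) come from a covering by strained neighborhoods.
For (3), note that the set of directions to $a_\alpha$ has diameter less than $2\delta$.
Apply the lower semicontinuity of angles to $(a_\alpha,a_\beta)$ and to $(b_\alpha,a_\beta)$, where $b_\alpha$ is the opposite point.
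This shows that, locally in $z$, the angle differs by at most $5\delta$ from any one of its values at a given point.
So we can patch local constants by a partition of unity.

Given a system, consider the symmetric matrix
\[G(z)=\Bigl(\sqrt{w_\alpha(z)w_\beta(z)}\,B_{\alpha\beta}(z)\Bigr).\]
It is locally a finite matrix, which we pad with infinitely many zero rows and columns.
Let $\lambda_1(z)\ge\lambda_2(z)\ge\dots\ge0$ be its largest eigenvalues, and put
\[O_k=\{z\in Q\mid\lambda_k(z)-\lambda_{k+1}(z)>1/20\},\qquad m-3\le k\le m.\]

\begin{lem}\label{lem:gap}
The four open sets $O_k$ cover $Q$.
\end{lem}

\begin{proof}
Fix $z$.
By Lemma \ref{lem:euc}, there are unit vectors $v_\alpha\in\R^m$ with $|B_{\alpha\beta}-v_\alpha\cdot v_\beta|\le\varkappa(\delta)$ for all indices of positive weight.
Since $\sum_\alpha w_\alpha=m-3$, replacing $B_{\alpha\beta}$ by $v_\alpha\cdot v_\beta$ changes $G$ by at most $\varkappa(\delta)$ in operator norm.
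The new matrix has the same nonzero eigenvalues as the operator
\[\sum_jw_j\sum_iv_{ji}v_{ji}^T\]
on $\R^m$.
This operator is within $\varkappa(\delta)$ of an average of orthogonal projections of rank $m-3$.

Such an average has $m$ eigenvalues in $[0,1]$, with sum $m-3$.
The four smallest ones have sum at least $1$, so the $(m-3)$-th largest is at least $1/4$.
Therefore $\lambda_{m-3}\ge1/4-\varkappa(\delta)$ and $\lambda_{m+1}\le\varkappa(\delta)$.
One of the four intervening gaps is at least $1/16-\varkappa(\delta)>1/20$.
\end{proof}

For $z\in O_k$, let $V_k(z)$ be the span of the eigenvectors for $\lambda_1(z),\dots,\lambda_k(z)$.
These spaces form a vector bundle $V_k$ of rank $k$ over $O_k$.
For $y\in M$ near $x(z)$, define $\phi_k(z,y)\in V_k(z)^*$ by
\[\phi_k(z,y)(e)=\sum_\alpha e_\alpha\sqrt{w_\alpha(z)}\,\Bigl(1-\exp\bigl(d(a_\alpha,x(z))-d(a_\alpha,y)\bigr)\Bigr).\]
Since $\phi_k(z,x(z))=0$, this is the germ of a map $x^*\tau M\to V_k^*$ over $O_k$.
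It has the following two properties.

\begin{enumerate}
\item[(a)] If $k<l$, then over $O_k\cap O_l$ we have $V_k\subset V_l$, and $\phi_k$ is the composition of $\phi_l$ with the linear map $V_l^*\to V_k^*$.
\item[(b)] Locally over $O_k$, the pair $(x^*\tau M,\phi_k)$ is isomorphic to the trivial microbundle with fiber $\R^k\times\R^{m-k}$ and its first projection.
\end{enumerate}

Property (a) is immediate.
For (b), choose a local frame $e^1,\dots,e^k$ of $V_k$ that is orthonormal for the form $G$, and put $c_{i\alpha}=e^i_\alpha\sqrt{w_\alpha}$.
Since $\lambda_k>1/20$, we have
\[\sum_\alpha|c_{i\alpha}|\le\sqrt{20n}\le5n,\qquad\sum_{\alpha,\beta}c_{i\alpha}c_{j\beta}B_{\alpha\beta}=I_{ij}.\]
So Lemma \ref{lem:sub} applies at each $z_0\in O_k$.
Near $z_0$, the map $\phi_k(z,\cdot)$ has the form $C(z)u$ plus a constant, where both $C(z)$ and the constant are continuous in $z$.
Pulling back the product structure of Lemma \ref{lem:sub}, and translating the zero section to the origin, gives (b).

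\subsection{The canonical linearization}

We say that a linearization of $x^*\tau M$ is \textit{adapted} to a system if there are closed subpolyhedra $F_k\subset O_k$ covering $Q$ such that $\phi_k$ is linear over $F_k$.

\begin{prop}\label{prop:lin}
Every system has an adapted linearization.
Any two adapted linearizations of $x^*\tau M$ are homotopic, even if they belong to different systems.
\end{prop}

\begin{proof}
\step{Step 1}
Let $H_k$ be the simplicial group of germs of homeomorphisms of $(\R^k\times\R^{m-k},0)$ of the form $(v,w)\mapsto(v,h(v,w))$.
The homotopy $(v,h(sv,w))$, $0\le s\le1$, deforms $H_k$ onto $\TOP(m-k)$ and its linear subgroup onto $\GL(m-k)$.
Since $m-k\le3$, \eqref{eq:low} shows that the inclusion of the linear subgroup in $H_k$ is a weak equivalence.

Over a simplex $\Delta\subset O_k$, trivialize $V_k$.
By (b), the pair $(x^*\tau M,\phi_k)$ is then an $H_k$-bundle, and a linearization making $\phi_k$ linear is a reduction to the linear subgroup.
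Hence every such linearization over $\partial\Delta$ extends over $\Delta$.

\step{Step 2}
Shrink the covering $\{O_k\}$ to a covering by closed subpolyhedra $F_k$, and triangulate $Q$ so that they are subcomplexes.
For a simplex $\Delta$, let $k(\Delta)$ be the largest $k$ with $\Delta\subset F_k$.
We construct a linearization by induction over the skeleta so that $\phi_{k(\Delta)}$ is linear over each $\Delta$.

A face $\Delta'$ of $\Delta$ satisfies $k(\Delta')\ge k(\Delta)$.
By (a), the map $\phi_{k(\Delta)}$ is therefore already linear over $\partial\Delta$, and Step 1 extends the linearization over $\Delta$.
By (a) again, the result is adapted.
The same argument extends a given linearization over a subcomplex, provided that it makes each $\phi_k$ linear over the part of $F_k$ in that subcomplex.

\step{Step 3}
Suppose that we are given two systems and adapted linearizations, with coverings $\{F_k^0\}$ and $\{F_k^1\}$.
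Over $Q\times[0,1]$, take the disjoint union of the two families of strainers.
Multiply their weights by $1-\chi(t)$ and $\chi(t)$, where $\chi=0$ on $[0,1/3]$ and $\chi=1$ on $[2/3,1]$.
Keep the given $B_{\alpha\beta}$, and choose the mixed ones as before.
This is a system over $Q\times[0,1]$.

Let $F_k$ be the union of $F_k^0\times[0,1/3]$, $F_k^1\times[2/3,1]$, and the $k$-th member of a polyhedral shrinking of the covering of the middle part.
By Step 2, the linearizations at the two ends extend over $Q\times[0,1]$.
\end{proof}

Apply this to a homotopy equivalence from a locally finite polyhedron to the manifold $M^\delta$.
We obtain a homotopy class of linearizations of $\tau M$ over $M^\delta$, which we call \textit{canonical}.
Adapted linearizations pull back under PL maps, and Proposition \ref{prop:lin} also applies to homotopies $Q\times[0,1]\to M^\delta$.
Hence the pullback of the canonical class by any map $Q\to M^\delta$ is represented by any adapted linearization over $Q$.

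\section{Proofs of Theorems \ref{thm:pl} and \ref{thm:ks}}\label{sec:pl}

We keep the notation of Section \ref{sec:lin}, and put
\[q=m-4,\qquad S=M\setminus M^\delta.\]
The set $S$ is closed, and $\dim S\le q$ by Theorem \ref{thm:dim}.
The canonical linearization defines a class
\[c\in H^4(M,M\setminus S;\Z_2),\]
whose image in $H^4(M;\Z_2)$ is $\ks(M)$.
Let $\gamma\in H_q^{\BM}(S;\Z_2)$ be its Poincar\'e dual.
Since $\dim S\le q$, the groups $H_q^{\BM}$ of the open subsets of $S$ form a sheaf (see \cite[Chapter V]{Br}).
So $\gamma$ has a closed support $F\subset S$ and comes from a unique class in $H_q^{\BM}(F;\Z_2)$.
Every nonempty open subset of $F$ carries a nonzero $q$-cycle, and hence has dimension $q$.

\subsection{The local index}

Fix $\delta'>0$ much smaller than $\delta$.
A \textit{transversal map} at $x\in M$ is a regular map
\[f=(d(a_1,\cdot),\dots,d(a_q,\cdot))\]
such that the $a_i$ are the first members of a $(q,\delta')$-strainer $(a_i,b_i)$ at $x$.
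This is an open condition.
A transversal map exists at every $q$-split point: take directions in $\R^q$ with pairwise angles slightly greater than $\pi/2$.

We will use the following observation twice.
\begin{enumerate}
\item[($*$)] Let $f$ be transversal at $x_0$.
Suppose that $x\ne y$ are sufficiently close to $x_0$, that $f(x)=f(y)$, and that a point $y^*$ satisfies
\begin{equation}\label{eq:ext}
\tfrac12d(x,y)\le d(y,y^*)\le2d(x,y),\qquad\tilde\angle xyy^*\ge\pi-\delta'.
\end{equation}
Then the pairs $(a_i,b_i)$ and $(x,y^*)$ form an $(m-3,\delta)$-strainer at $y$.
\end{enumerate}
Indeed, $\tilde\angle a_iyx$ is close to $\pi/2$ because $d(a_i,x)=d(a_i,y)$.
By \cite[5.6]{BGP}, the comparison angles at $y$ between $a_i$ or $b_i$ and a point very close to $y$ agree with the true angles up to $\varkappa(\delta')$.
Since the pairs $(a_i,b_i)$ and $(x,y^*)$ are almost opposite at $y$, the other three angles are also within $\varkappa(\delta')$ of $\pi/2$.

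Let $f$ be transversal at $x\in M$.
For small $r>0$, put
\[Z=\{y\in M\mid f(y)=f(x),\ d(x,y)\le r\},\qquad L=\{y\in Z\mid d(x,y)=r\}.\]
By \eqref{eq:out} and ($*$), we have $Z\setminus\{x\}\subset M^\delta$.
By Lemma \ref{lem:sub}, the map $(f,d(x,\cdot))$ is a submersion on $M$ along $Z\setminus\{x\}$, and its fibers are $3$-manifolds.
A proper submersion with manifold fibers is a bundle \cite[\S6]{Si}.
So $Z$ is the closed cone over the closed $3$-manifold $L$.
By Lemma \ref{lem:hom}, $L$ is a homology sphere.
Thus $Z$ is a manifold at $x$ if and only if $L$ is simply connected, that is, $L\cong S^3$.
Restricting $c$ gives an element
\[c(Z,L)\in H^4(Z,L;\Z_2)=\Z_2.\]

\begin{lem}\label{lem:ind}
If $L\cong S^3$, then $c(Z,L)=0$.
If $L$ is homeomorphic to the Poincar\'e sphere, then $c(Z,L)=1$.
\end{lem}

\begin{proof}
\step{Step 1}
Over $L$, use the system with the single strainer $a_1,\dots,a_q,x$.
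Its matrix $G$ is close to the identity of size $m-3$, so $O_{m-3}=L$.
The map $\phi_{m-3}$ is $(f,d(x,\cdot))$ followed by a diffeomorphism of the target.
Trivialize $(f,d(x,\cdot))$ near $L$ and choose a smooth structure on $L$.
The product smoothing gives an adapted linearization, which represents the canonical class over $L$.

On the other hand, by Theorem \ref{thm:fib}(1), a neighborhood of $Z$ in $M$ is a product $C(L)\times B^q$, with $f$ as the second projection.
The complement of its core has the product smoothing
\[(L\times(0,1))\times B^q,\]
which also gives a linearization over $L$.
We may choose the two product structures so that they agree on the fiber of $f$ through $x$ near $L$.
Both linearizations can then be taken to make $f$ linear and to induce the same linearization of its kernel.
The deformation $(v,h(sv,w))$ in the proof of Proposition \ref{prop:lin} shows that they are homotopic.

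Consequently, $c(Z,L)$ is the obstruction to extending the stable PL structure on the tangent microbundle of $(C(L)\setminus\{o\})\times B^q$ across the core.

\step{Step 2}
If $L\cong S^3$, the smoothing itself extends, so the obstruction vanishes.

Suppose that $L$ is the Poincar\'e sphere.
Let $W$ be the $E_8$-plumbing bounded by $L$, and let $Y$ be $W$ with the cone over $L$ attached.
The product $Y\times T^q$ with a torus is a topological manifold, because $C(L)\times B^q$ is one.
It is triangulated, and $L$ has Rokhlin invariant $1$.
By the formula in \cite{GS}, \cite{Mat}, its Kirby--Siebenmann class is dual to $\{o\}\times T^q$, and so is nonzero.
This class is the image of the relative obstruction in
\[H^4(Y\times T^q,(Y\setminus\{o\})\times T^q;\Z_2)\cong H^4(Z,L;\Z_2).\]
By Step 1, that obstruction is $c(Z,L)$.
\end{proof}

\subsection{The support of the obstruction}

\begin{prop}\label{prop:supp}
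Every nonempty open subset of $F$ contains a point $x$ at which the fiber in $M$ of some regular map of rank $q$ is not a manifold.
\end{prop}

\begin{proof}
The given open subset has dimension $q$, so it contains a $q$-split point by Theorem \ref{thm:dim}.
Let $f$ be transversal at this point.
We restrict attention to a small neighborhood $U$ of it in $M$, on which $f$ is transversal and ($*$) applies.

\step{Step 1}
We show that $f$ is injective on a nonempty open subset of $F\cap U$.
Let $A_j$ be the set of $x\in F\cap U$ such that, for every $y\in X$ with $0<d(x,y)<1/j$, there is a point $y^*$ satisfying \eqref{eq:ext}.
The sets $A_j$ are closed in $F\cap U$, and they cover it by \eqref{eq:out}.
By Baire's theorem, we can shrink $U$ so that
\[\emptyset\ne F\cap U\subset A_j,\qquad\diam U<1/j\]
for some $j$.
If two distinct points $x,y\in F\cap U$ had the same image, then ($*$) would give $y\in M^\delta$.
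This contradicts $F\subset S$.

\step{Step 2}
Take any $x\in F\cap U$, and suppose that the fiber of $f$ is a manifold at $x$.
Then $L\cong S^3$, the set $Z$ is a $4$-ball, and $c(Z,L)=0$ by Lemma \ref{lem:ind}.

Choose a product neighborhood $Z\times B^q\subset U$ of $x$, with $f$ as the second projection and $L\times B^q\subset M^\delta$.
The restriction of $f$ to $F'=F\cap(Z\times B^q)$ is proper and injective.
It is therefore a homeomorphism onto a closed subset of $B^q$.
The class $\gamma|_{F'}$ is nonzero, while a proper closed subset of $B^q$ has no $q$-dimensional Borel--Moore homology.
So $f:F'\to B^q$ is a homeomorphism, and $f_*(\gamma|_{F'})=[B^q]$.

On the other hand, Poincar\'e duality identifies the restriction
\[H^4(Z\times B^q,(Z\times B^q)\setminus F';\Z_2)\to H^4(Z\times B^q,L\times B^q;\Z_2)\]
with $f_*:H_q^{\BM}(F';\Z_2)\to H_q^{\BM}(B^q;\Z_2)$.
Hence $c(Z,L)=1$, a contradiction.
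\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:pl} and \ref{thm:main}(2)]
There is nothing to prove for strata of dimension at most $3$.
Otherwise, take $M=\mathring E$.
By Theorem \ref{thm:form}, all regular fibers in $M$ are manifolds.
Proposition \ref{prop:supp} shows that $F$ is empty.
Hence $c=0$ and $\ks(M)=0$.
Theorem \ref{thm:main}(2) is the case $\mathring E=X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ks}]
Take $M=E=X$, so that $q=n-4$.
Let $\mathcal P$ be the class of fiber germs that are not manifold germs.
By Lemma \ref{lem:hom}, it is $q$-isolated.
Let $N$ be the corresponding set in Proposition \ref{prop:ext}.
Then $\bar N$ is extremal, and $N$ is a $q$-manifold that is open in $\bar N$.
By Proposition \ref{prop:ext}(1), the set $\bar N\setminus N$ contains no $q$-split point, so its dimension is at most $q-1$.
By Theorem \ref{thm:dim}, the $q$-split points are dense in $N$.

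\step{Step 1}
We identify the singularity at a $q$-split point $x$.
Write $T_x=\R^q\times C(\Sigma)$.
Since $T_x$ is homeomorphic to an open subset of $X$, the argument of Lemma \ref{lem:hom} shows that $\Sigma$ is a closed $3$-manifold with the homology of a sphere.
It has curvature at least $1$, so its fundamental group is finite.
Thus $\Sigma$ is homeomorphic to $S^3$ or to the Poincar\'e sphere.

Apply Theorem \ref{thm:stab} to the convergence $(\lambda_iX,x)\to T_x$ and to the distance map whose fibers are given by \eqref{eq:graph}.
It identifies $Z(f_i,x)$, as a topological germ, with the germ of $C(\Sigma)$ at some point.

If $x\in N$, then $Z(f_i,x)$ is not a manifold germ, by Proposition \ref{prop:ext}(1).
So that point is the vertex, and $\Sigma$ is the Poincar\'e sphere.
Now let $f$ be transversal at $x$, with link $L$ as above.
By Proposition \ref{prop:split}, the germs of $C(L)$ and $C(\Sigma)$ at their vertices are homeomorphic.
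Hence $\pi_1(L)\cong\pi_1(\Sigma)$, and $L$ is also the Poincar\'e sphere.

Conversely, if $\Sigma$ is the Poincar\'e sphere, then the images of the vertex under the embeddings $\theta_i$ are points of $N$ converging to $x$.
These two statements prove that $P=\bar N$.

\step{Step 2}
Proposition \ref{prop:supp} gives $F\subset\bar N$.
At a $q$-split point $x\in N$, Step 1 and Lemma \ref{lem:ind} give $c(Z,L)=1$ for all small $r$.
So $c$ does not vanish on any neighborhood of $x$, and $x\in F$.
Hence $F=\bar N=P$.

Thus $\gamma$ is a class in $H_q^{\BM}(P;\Z_2)$ that is nonzero near every point of the manifold $N$.
It therefore restricts to the fundamental class of $N$.
It is the only such class, since $\dim(P\setminus N)<q$.
This is the fundamental class of $P$, and by construction it is dual to $\ks(X)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:vol}]
Suppose that $T_x=\R^{n-4}\times C(\Sigma)$, where $\pi_1(\Sigma)$ has order $120$.
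Volume comparison for the universal cover of $\Sigma$ gives
\[\frac{\vol\Sigma_x}{\vol S^{n-1}}=\frac{\vol\Sigma}{\vol S^3}\le\frac1{120}.\]
So the hypothesis implies that $P$ is empty.
The second statement follows from the example below.
\end{proof}

\begin{ex}\label{ex:sharp}
The space $Y$ in the proof of Lemma \ref{lem:ind} has a metric that is Riemannian away from $o$ and is the flat cone over the round Poincar\'e sphere near $o$.
Its product with a flat torus $T^{n-4}$, $n\ge5$, is a compact Alexandrov space.
By the double suspension theorem, it is a topological manifold.
Here $P=\{o\}\times T^{n-4}$ is not null-homologous, so there is no PL structure.
The volume ratio in Corollary \ref{cor:vol} equals $1/120$ on $P$ and $1$ elsewhere.
See \cite{GQ} for further examples, which arise as collapsed limits of Riemannian manifolds.
\end{ex}

\begin{rem}
Theorem \ref{thm:ks} shows that, in dimension at least $5$, an Alexandrov space whose iterated spaces of directions are all spheres has a PL structure, whether or not it has proper extremal subsets.
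So the infinitesimal condition in \cite[Conjecture 1.3]{F} does imply the global structure that it was meant to express.
\end{rem}

\end{document}
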